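\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\too}{\longrightarrow}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Z}{\mathbb{Z}}
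\newcommand{\Dm}{D^-_{\mathrm{coh}}}
\newcommand{\Db}{D^b_{\mathrm{coh}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\title{Slices for Artin $n$-stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Near a point with linearly reductive stabilizer $G$, an algebraic
  stack with affine stabilizers has a chart $[W/G]$ with $W$ affine.
  We prove that Artin $n$-stacks have smooth charts of this form for
  every $n$, provided that their higher stabilizers are unipotent.
  The proof rests on an algebraization theorem for maps to higher
  stacks, which we obtain by killing stabilizers with $n$-bundles
  built from cocycles.  The same theorem shows that mapping stacks and
  fixed point stacks with these targets are Artin.  A family of
  2-groups over a cusp shows that the results fail if the higher
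  stabilizers are only assumed to be affine.
\end{abstract}

\maketitle

\section{Introduction}
Luna's slice theorem \cite{Lun} describes the action of a reductive group on an affine variety near a closed orbit. Alper, Hall and Rydh \cite{AHR} showed that a description of this kind is intrinsic to algebraic stacks. On a finitely presented stack with affine stabilizers over an algebraically closed field, a rational point with linearly reductive stabilizer $G$ has an \'etale neighborhood $[W/G]$ with $W$ affine. Their theorem underlies the existence theory of good moduli spaces \cite{AHH}. It has been extended to general bases, and to derived stacks whose classical part is a 1-stack \cite{AHHR}.

Many moduli problems lead instead to the Artin $n$-stacks of Simpson \cite{Sim}, in which a point $x$ has a sequence of stabilizers $\pi_1(X,x),\ldots,\pi_n(X,x)$. To our knowledge, it has remained open whether the slice theorem holds for these. The obstacle lies in one step of the proof. Deformation theory produces the chart on every infinitesimal neighborhood of $BG$, and this formal map must then be algebraized. For 1-stacks, one uses Tannaka duality \cite{BHL,HR} to recover a map from its effect on coherent sheaves. But coherent sheaves do not see the stabilizers $\pi_j$ for $j\ge 2$.

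The same step confines the algebraicity theorems for mapping stacks of Hall and Rydh \cite{HR}, and of Halpern-Leistner and Preygel \cite{HLP}, to targets whose classical part is a 1-stack. For higher targets, the closest results we know concern connected stacks over a field of characteristic zero: Simpson's work on very presentable stacks \cite{Sim}, and Lurie's Tannaka duality for generalized algebraic gerbes \cite{Lur11}. Particular targets, such as the stack of perfect complexes, can also be treated directly \cite{TVa}.

Following To\"en \cite{Toe05}, call an Artin stack \emph{special} if its groups $\pi_1$ are affine and its groups $\pi_j$ are unipotent for $j\ge2$. The moduli stacks of objects in dg-categories \cite{TVa} are locally of this kind. In Theorem \ref{thm:slice}, we show that every map from $BG$ to a special stack, for $G$ linearly reductive, extends to a smooth chart $[W/G]$ with $W$ affine. This holds for all $n$ and in all characteristics. In Theorem \ref{thm:map}, we show that stacks of maps to a special stack are Artin, when the source is a proper flat algebraic space, $BG$, or $[\mathbb{A}^1/\Gm]$. Both results follow from the algebraization Theorem \ref{thm:alg}. In Theorem \ref{thm:cusp}, we show that the slice theorem fails for a 2-stack whose groups $\pi_1$ and $\pi_2$ are all equal to $\Gm$.

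One step of our method resembles a construction in Wolfson's work on descent for $n$-bundles \cite{Wol}. He pulls back the universal $K(A,n)$-bundle along a cocycle, and shows by strictification that the result descends to a finite dimensional higher stack. In this way he passes from the spin group to the string group without leaving finite dimensional geometry. We use similar pullbacks to take a stack apart. Given a formal section of $X\to S$, we repeatedly replace $X$ by a stack which is generically such a bundle, chosen so that the section lifts and a stabilizer shrinks. After finitely many steps, an open substack of $X$ is isomorphic to an open substack of $S$, and the section can be algebraized by descent. Tannaka duality enters only for ordinary gerbes over a field.

\subsection*{Outline}
In Section \ref{sec:stacks}, we fix conventions and list the facts about higher Artin stacks that we use. The axioms of \cite{Wol} exclude singular schemes, so we rely on the algebraic foundations of \cite{Toe11,TVe}. In Section \ref{sec:stric}, we strictify a stack near a generic point, and find cocycles which detect its stabilizers. This is where unipotence is needed.

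In Section \ref{sec:descent}, we prove a descent theorem for sections of a stack which is generically trivial. In Section \ref{sec:alg}, we introduce the relevant $n$-bundles and prove the algebraization theorem.

Sections \ref{sec:slice} and \ref{sec:map} contain the applications to slices and to mapping stacks. Given Theorem \ref{thm:alg}, these follow the strategies of \cite{AHR} and of \cite{HLP,HR}. In Section \ref{sec:cusp}, we construct the counterexample.

\section{Higher Stacks}\label{sec:stacks}
A \emph{stack} is an \'etale sheaf of $\infty$-groupoids on ordinary affine schemes. An \emph{Artin stack} is a geometric stack in the sense of \cite{Sim,TVe}. Pridham \cite{Pri13} has shown that these are the stacks presented by higher groupoids in schemes, with smooth surjections as covers. An \emph{Artin $n$-stack} is one whose values are $n$-truncated; every Artin stack is an $n$-stack for some $n$. An \emph{algebraic stack} is an Artin 1-stack.

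\begin{definition}
  An Artin stack is \emph{Noetherian} if it has a smooth atlas by a Noetherian affine scheme, and all its iterated diagonals are quasi-compact. A map of Artin stacks is \emph{finitely presented} if it is locally of finite presentation, and it and all its iterated diagonals are quasi-compact.
\end{definition}

For $X$ Noetherian, $\Dm(X)$ and $\Db(X)$ denote the $\infty$-categories of bounded above and of bounded complexes with coherent cohomology. Pullbacks and tensor products of complexes are derived. We use the following standard facts.
\begin{enumerate}
\item[(A)] \emph{Flat descent} \cite{Toe11}. Artin stacks are fppf sheaves. One obtains the same class of stacks if, in the definition, the \'etale topology is replaced by the fppf topology, and smooth atlases by flat atlases locally of finite presentation.
\item[(B)] \emph{Finiteness.} On a Noetherian Artin stack, every quasi-coherent sheaf is the union of its coherent subsheaves. For $C\in\Dm(X)$, the functor $\Hom(C,-)$ commutes with filtered colimits of uniformly bounded below quasi-coherent complexes. Both statements are proved as for algebraic stacks, using a smooth hypercover by Noetherian affine schemes.
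\item[(C)] \emph{Deformation theory} \cite[Sections 2.2.3 and 2.2.4]{TVe}. An Artin stack extends to a derived Artin stack with the same values on ordinary rings. In particular, it is infinitesimally cohesive, and a finitely presented map $X\to S$ of Noetherian stacks has a cotangent complex $L_{X/S}\in\Dm(X)$. Let $T'\subset T$ be a closed immersion of algebraic stacks over $S$, with ideal $M$ of square zero. The space of extensions to $T$ of an $S$-map $\sigma\colon T'\to X$ is the space of null-homotopies of a map $\sigma^*L_{X/S}\to M[1]$, naturally in $T'\subset T$. It is non-empty if $X\to S$ is smooth and $T$ is affine.
\end{enumerate}

For stacks $X$ and $T$ over $S$, write $\Gamma(T,X)$ for the space of $S$-maps $T\to X$. Two sections $\sigma,\sigma'\in\Gamma(S,X)$ have a \emph{morphism space}
\begin{equation*}
  \Omega(\sigma,\sigma')=S\times_{X\times_SX}X ,
\end{equation*}
whose sections are the paths from $\sigma$ to $\sigma'$. If $X\to S$ is finitely presented and $n$-truncated, then $\Omega(\sigma,\sigma')\to S$ is finitely presented and $(n-1)$-truncated (compare \cite[Section 3]{Wol}). Our inductions on $n$ begin at $n=-2$, where $X\to S$ is an isomorphism.

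\begin{lemma}\label{lemma:local}
  Let $R$ be a complete Noetherian local ring with separably closed residue field, let $I$ be a proper ideal, and let $X$ be an Artin stack over $R$. Then
  \begin{equation*}
    \Gamma(\Spec R,X)\too\lim_m\Gamma(\Spec R/I^{m+1},X)
  \end{equation*}
  is an equivalence.
\end{lemma}
\begin{proof}
  By induction on $n$, the lemma holds for morphism spaces, so the map is fully faithful. Let $(\xi_m)$ be a point of the target. Since $R/I$ is strictly henselian, $\xi_0$ lifts to a smooth affine chart $W\to X$. By (C), the $\xi_m$ lift compatibly. The lifts define a point of $W(R)$.
\end{proof}

\section{Strictification}\label{sec:stric}
Write $\tau_jX$ for the $j$-truncation of $X$ as an fppf sheaf. This is the counterpart of the strictification in \cite[Section 4]{Wol}, and like it, it need not be representable. It is representable generically, as To\"en observed in \cite{Toe05}.

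\begin{proposition}\label{prop:gerbe}
  Let $X$ be a reduced and irreducible Noetherian Artin stack. There is a dense open substack $X^\circ$ such that each $\tau_jX^\circ$, $j\ge0$, is a Noetherian Artin stack, the maps $X^\circ\to\tau_jX^\circ$ are smooth, and $\tau_0X^\circ$ is an integral affine scheme.
\end{proposition}
\begin{proof}
  Suppose that $X$ is an $n$-stack. If $n=0$, it is a quasi-separated algebraic space, and it has a dense open affine subscheme. If $n>0$, the sheaf $\pi_n$ is the $n$-fold inertia $X^{S^n}\to X$, which is a finitely presented relative group algebraic space. By generic flatness, we may shrink $X$ so that it is flat.

  Locally on $\tau_{n-1}X$ for the fppf topology, the map $X\to\tau_{n-1}X$ is the projection from $K(\pi_n,n)$. By (A), it is a smooth relative Artin stack, and an atlas of $X$ exhibits $\tau_{n-1}X$ as a reduced Artin stack. The iterated diagonals of $\tau_{n-1}X$ are quasi-compact, because $X^{S^j}\to(\tau_{n-1}X)^{S^j}$ is surjective for all $j$. We conclude by induction on $n$.
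\end{proof}

Let $x$ be a point of a Noetherian Artin stack $X$, and apply the proposition to the reduced closure of $x$. Denote the function field of $\tau_0X^\circ$ by $k(x)$. The \emph{residual gerbe} $\G_x$ is the generic fiber of $X^\circ\to\tau_0X^\circ$. The map $j_x\colon\G_x\to X$ is a monomorphism. A geometric point $\bar x\colon\Spec L\to\G_x$ is faithfully flat, so coherent sheaves on $\G_x$ are vector bundles. The fppf homotopy sheaves $\pi_j(X,\bar x)=\pi_j(\G_x,\bar x)$ are group schemes of finite type over $L$.

We say that $x$ is a \emph{reduced generic point} if it is the generic point of a reduced and irreducible open substack. In this case $j_x$ is flat, and $j_x^*Rj_{x*}$ is the identity on bounded below quasi-coherent complexes. It then follows from (B) that $\Coh(\G_x)$ is the Serre quotient of $\Coh(X)$ by the sheaves which vanish at $x$.

\begin{definition}[To\"en]
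  A Noetherian Artin stack $X$ is \emph{special} if, at every geometric point, $\pi_1(X,\bar x)$ is affine and $\pi_j(X,\bar x)$ is unipotent for $j\ge2$.
\end{definition}

Unipotent group schemes are not assumed to be smooth or connected. The affine and the unipotent group schemes are each closed under subgroups, quotients and extensions. By the long exact sequence of homotopy groups, a Noetherian fiber product of special stacks is special. In particular, this applies to morphism spaces.

Let $N$ be a vector bundle on $X$, and let $i\ge2$. A class $c\in H^i(X,N)$ is represented by a section of $K(N,i)\to X$, and so it induces a homomorphism
\begin{equation*}
  c_*\colon\pi_i(X,\bar x)\too N_{\bar x} .
\end{equation*}

\begin{lemma}\label{lemma:cocycle}
  Let $\G$ be a residual gerbe of a special stack, let $\bar x\colon\Spec L\to\G$ be a geometric point, and write $\pi_j=\pi_j(\G,\bar x)$.
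  \begin{enumerate}
  \item Suppose that $i$ is the least integer $\ge2$ with $\pi_i\ne0$. There is a vector bundle $N$ on $\G$ and a class $c\in H^i(\G,N)$ with $c_*\ne0$.
  \item Suppose that $\pi_j=0$ for all $j\ge2$. There is a vector bundle $N$ on $\G$ such that $\pi_1$ acts faithfully on $N_{\bar x}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $\G'=\G\times_{\tau_1\G}\Spec L$. Since $\pi_1$ is affine, the projection $h\colon\G'\to\G$ is affine. By (B), $h_*\OO$ is the union of its coherent subsheaves $N$.

  In the first case, $\tau_i\G'=K(\pi_i,i)$. Since $\pi_i$ is unipotent, there is a non-zero homomorphism $\chi\colon\pi_i\to\Ga$. It determines a class
  \begin{equation*}
    c'\in H^i(\G',\OO)=H^i(\G,h_*\OO)=\colim_N H^i(\G,N)
  \end{equation*}
  with $c'_*=\chi$. Choose a representative $c\in H^i(\G,N)$. The map $h^*N\to\OO$ carries $h^*c$ to $c'$. Hence $\chi$ factors through $c_*$, and $c_*\ne0$.

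  In the second case, $\G'=\Spec L$, and the fiber of $h_*\OO$ at $\bar x$ surjects equivariantly onto the regular representation of $\pi_1$. The kernels of the actions on the $N_{\bar x}$ therefore have trivial intersection. Since $\pi_1$ is Noetherian, one of them is trivial.
\end{proof}

These cocycles need not extend beyond the generic point. Their cones do.

\begin{lemma}\label{lemma:extend}
  Let $x$ be a reduced generic point of a Noetherian Artin stack $X$. Every $P_x\in\Db(\G_x)$ is the restriction of an object of $\Db(X)$.
\end{lemma}
\begin{proof}
  For $b$ large, $F=\tau^{\le b}Rj_{x*}P_x$ is a bounded quasi-coherent complex with $j_x^*F\simeq P_x$. We make its cohomology coherent from the top down. Suppose that $\tau^{>a}F$ is coherent, and write $H=H^a(F)$ as the union of its coherent subsheaves $H_\lambda$. The obstruction to extending the projection $\tau^{\le a}F\to(H/H_\lambda)[-a]$ over $F$ lies in
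  \begin{equation*}
    \Hom\bigl((\tau^{>a}F)[-1],(H/H_\lambda)[-a]\bigr) .
  \end{equation*}
  By (B), the colimit of these groups is zero. Choose $\lambda$ so large that the obstruction vanishes and $j_x^*(H/H_\lambda)=0$. Replace $F$ by the fiber of an extension $F\to(H/H_\lambda)[-a]$. This replaces $H$ by $H_\lambda$, and changes neither $j_x^*F$ nor the other cohomology sheaves.
\end{proof}

\section{Descent from a Formal Neighborhood}\label{sec:descent}
In this section, we glue a section over the formal ne\-igh\-bor\-hood of a closed substack to a section over its complement. For algebraic stacks, much more general gluing theorems are known (see \cite{MB,HR}). The case we need holds for all $n$, with no condition on stabilizers.

Let $\fa\subset A[y]=A[y_1,\ldots,y_d]$ be an ideal with a chosen finite set of generators. Elkik's Jacobian ideal $H_\fa\subset A[y]$ cuts out the locus where $\Spec A[y]/\fa$ fails to be smooth over $A$. For any map $A\to A'$, its image is contained in $H_{\fa A'[y]}$ \cite[Section 0.2]{Elk}.

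\begin{theorem}[Elkik {\cite[Th\'eor\`eme 2]{Elk}}]\label{thm:elkik}
  Let $(A,K)$ be a Noetherian henselian pair, and let $h\ge0$. There are integers $n_0$ and $r$ with the following property. For any $\fa$, any $n>n_0$, and any $a\in A^d$ with $\fa(a)\subset K^n$ and $K^h\subset H_\fa(a)$, there is a zero of $\fa$ in $A^d$ congruent to $a$ modulo $K^{n-r}$.
\end{theorem}

\begin{corollary}\label{cor:elkik}
  Let $(A,K)$ be as above, with completion $\hat A$, and let $\hat U=\Spec\hat A\setminus V(K)$. Let $W$, $W'$ and $W''$ be affine $A$-schemes of finite type.
  \begin{enumerate}
  \item If $w\in W(\hat A)$ maps $\hat U$ into the smooth locus of $W$ over $A$, then $w$ is a $K$-adic limit of points of $W(A)$.
  \item If $w'\in W'(\hat A)$ maps $\hat U$ into the smooth locus of a map $g\colon W'\to W''$, then every point of $W''(\hat A)$ sufficiently close to $g(w')$ lifts to $W'(\hat A)$.
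  \end{enumerate}
\end{corollary}
\begin{proof}
  For the first part, write $W=\Spec A[y]/\fa$. By hypothesis, $H_\fa(w)\supset K^h\hat A$ for some $h$. If $a\in A^d$ is congruent to $w$ modulo $K^n$ with $n>h$, then $\fa(a)\subset K^n$, and $H_\fa(a)\supset K^h$ by Nakayama's lemma. Apply the theorem.

  For the second, write $W''=\Spec C$ and $W'=\Spec C[y]/\fa$, so that $w'$ is given by $c_0\colon C\to\hat A$ and $a\in\hat A^d$. Again $H_\fa(c_0,a)\supset K^h\hat A$ for some $h$. If $c$ is congruent to $c_0$ modulo $K^n$ with $n>h$, then $\fa(c,a)\subset K^n\hat A$ and $H_\fa(c,a)\supset K^h\hat A$. Apply the theorem over $\hat A$ to the fiber of $g$ at $c$, noting that $n_0$ does not depend on $c$.
\end{proof}

Let $S$ be a Noetherian algebraic stack, and let $K\subset\OO_S$ be an ideal. Put $Z_l=V(K^{l+1})$ and $U=S\setminus Z_0$. Let $X\to S$ be a finitely presented Artin stack, and let $J\subset\OO_X$ be an ideal such that
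\begin{equation*}
  X^\circ=X\setminus V(J)
\end{equation*}
maps isomorphically onto $U$. Denote by $\Gamma^\circ(S,X)$ the space of those sections which map $U$ into $X^\circ$.

\begin{theorem}\label{thm:desc}
  The map
  \begin{equation*}
    \Gamma^\circ(S,X)\too\lim_l\Gamma(Z_l,X)
  \end{equation*}
  is fully faithful. A point $\zeta=(\zeta_l)$ is in its essential image if there is an $h$ such that $\zeta_l^{-1}(J)\supset K^h\OO_{Z_l}$ for all $l$.
\end{theorem}
\begin{proof}
  We argue by induction on $n$, where $X\to S$ is $n$-truncated. If $\sigma,\sigma'\in\Gamma^\circ(S,X)$, then $\Omega=\Omega(\sigma,\sigma')\to S$ is an isomorphism over $U$. Apply the inductive hypothesis to $\Omega$ and the ideal $K\OO_\Omega$. The conditions on sections and on formal sections are vacuous, so $\Gamma(S,\Omega)\simeq\lim_l\Gamma(Z_l,\Omega)$. This is full faithfulness. It holds equally after base change to any smooth affine scheme over $S$.

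  The lifts of $\zeta$ therefore form a sheaf on the smooth site of $S$ whose values are empty or contractible. It suffices to find lifts locally. There is one over $U$, so we may work near a point of $Z_0$, with $S=\Spec A$.

  Choose smooth affine atlases $W\to X$ and $W'\to W\times_XW$. After an \'etale localization, $\zeta_0$ lifts to $W$, and the resulting diagonal point of $W\times_XW$ lifts to $W'$. By (C), these lifts extend compatibly over all the $Z_l$. We obtain a point $w\in W(\hat A)$ which induces $\zeta$, and a point $w'\in W'(\hat A)$ over $(w,w)$.

  Let $W^\circ\subset W$ be the preimage of $X^\circ$. Since ideals of $\hat A$ are $K$-adically closed, the hypothesis on $\zeta$ gives $w^{-1}(J)\supset K^h\hat A$. Thus $w$ maps $\hat U$ into $W^\circ$. The scheme $W^\circ$ is smooth over $A$. Moreover,
  \begin{equation*}
    W^\circ\times_XW^\circ=W^\circ\times_SW^\circ ,
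  \end{equation*}
  so $W'\to W\times_SW$ is smooth along $w'(\hat U)$.

  Let $A^h$ be the henselization of $A$ along $K$. By Corollary \ref{cor:elkik}, there is a point $w_1\in W(A^h)$, congruent to $w$ modulo $K^{h+1}$, such that $(w_1,w)$ lifts to $W'(\hat A)$. Then $w_1$ and $w$ have isomorphic images in $X$, so $w_1$ induces $\zeta$. By Nakayama's lemma, $w_1^{-1}(J)\supset K^hA^h$. The point $w_1$, together with this inclusion, is defined over an \'etale neighborhood of $Z_0$. It is the required local lift.
\end{proof}

\section{n-Bundles and Algebraization}\label{sec:alg}
Let $X$ be a Noetherian Artin stack, let $P\in\Dm(X)$, and let $E$ be a vector bundle on $X$. Denote by $\V(P,E)\to X$ the stack whose sections over $T\to X$ form the space $\Map(P_T,E_T)$. When $P$ is the cone of a cocycle, the proof of the next lemma identifies $\V(P,E)$ with a pullback of a universal bundle, as in \cite[Section 7]{Wol}. Allowing a general $P$ lets us extend that bundle across the locus where the cocycle is undefined.

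\begin{lemma}\label{lemma:bundle}\mbox{}
  \begin{enumerate}
  \item The map $\V(P,E)\to X$ is a finitely presented map of Artin stacks. If $X$ is special, so is $\V(P,E)$.
  \item Let $N$ be a vector bundle, let $i\ge2$, and let $P$ be the cone of $c\colon\OO[-i]\to N$. Let $(\bar x,\varphi)$ be a geometric point of $\V(P,E)$ such that $\varphi$ is injective on $H^0(P_{\bar x})=N_{\bar x}$. Then
    \begin{equation*}
      \pi_j(\V(P,E),(\bar x,\varphi))=
      \begin{cases}
        \pi_j(X,\bar x) , & j>i , \\
        \ker c_* , & j=i .
      \end{cases}
    \end{equation*}
  \end{enumerate}
\end{lemma}
\begin{proof}
  The first assertion is smooth-local on $X$. We may assume that $E=\OO$ and that $P$ is a complex of finite free modules $P^a$, $a\le b$. Then $\V(P,E)$ is presented by the simplicial abelian group scheme associated to the complex
  \begin{equation*}
    (P^b)^\vee\too\cdots\too(P^1)^\vee\too\ker\bigl((P^0)^\vee\to(P^{-1})^\vee\bigr) .
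  \end{equation*}
  The last term is affine and finitely presented, and the others are smooth, so this is a finitely presented Artin stack. The homotopy groups of its geometric fibers are vector groups. The long exact sequence shows that it is special if $X$ is.

  In the second part, a map $P\to E$ consists of a map $\varphi\colon N\to E$ and a null-homotopy of $\varphi c$. Thus $\V(P,E)$ is the pullback of the universal $K(E,i-1)$-bundle along the cocycle
  \begin{equation*}
    \varphi c\colon\V(N,E)\too K(E,i) .
  \end{equation*}
  Since $\V(N,E)\to X$ is affine, it is an isomorphism on $\pi_j$ for $j\ge2$. In the long exact sequence of the bundle, the connecting map on $\pi_i$ is $\pm\varphi c_*$, and its kernel is $\ker c_*$.
\end{proof}

\begin{definition}
  Let $S$ be a Noetherian algebraic stack, let $I\subset\OO_S$ be an ideal, and put $S_m=V(I^{m+1})$. The pair $(S,I)$ is \emph{complete} if
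  \begin{enumerate}
  \item[(a)] the functor $\Coh(S)\to\lim_m\Coh(S_m)$ is an equivalence, and
  \item[(b)] $R\Gamma(S,F)\simeq R\lim_mR\Gamma(S,F/I^{m+1}F)$ for every coherent sheaf $F$.
  \end{enumerate}
  It is \emph{admissible} if, in addition, either $S$ is an algebraic space, or $S$ has affine stabilizers and every coherent sheaf on $S$ is a quotient of a vector bundle.
\end{definition}

Both properties pass to closed substacks. By (a), every non-empty closed substack of $S$ meets $S_0$, and an ideal of $\OO_S$ is determined by its images in the $\OO_{S_m}$.

\begin{example}\label{ex:complete}
  The following pairs are admissible. Here $(R,\fm)$ is a complete Noetherian local ring, and $G$ is a linearly reductive group scheme over a field $k$.
  \begin{enumerate}
  \item $S$ is a proper algebraic space over $R$, and $I=\fm\OO_S$ \cite[Chapter V]{Knu}.
  \item $S=[\Spec A/G]$, where $A$ is of finite type over $A^G=R$, and $I=\fm\OO_S$ \cite[Theorem 1.1]{GZB}.
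  \item $S$ is as in (2), and $I$ is the ideal of a $G$-fixed $k$-point \cite[Theorem 1.3]{AHR}.
  \end{enumerate}
  In the last two cases the references give (a). Condition (b) follows from (a), because taking invariants is exact.
\end{example}

The following consequence of completeness is well known (compare \cite{BHL,HLP}).

\begin{lemma}\label{lemma:derived}
  If $(S,I)$ is complete, then $\Dm(S)\to\lim_m\Dm(S_m)$ is an equivalence.
\end{lemma}
\begin{proof}
  For a Noetherian ring $A$, we have $\lim_m\Dm(A/I^{m+1})\simeq\Dm(\hat A)$ \cite[Section 2]{HLP}, and completion preserves flat maps of Noetherian rings. By smooth descent, the target has a left complete t-structure with heart $\lim_m\Coh(S_m)$, and the functor is t-exact. It is an equivalence on hearts by (a).

  Let $C$ and $F$ be coherent. By the Artin--Rees lemma, the systems $\mathcal{E}xt^q(C,F/I^{m+1}F)$ and $\mathcal{E}xt^q(C,F)/I^{m+1}$ are pro-isomorphic. By (b), the functor induces isomorphisms on all the groups $\Ext^q(C,F)$. It is therefore an equivalence on bounded objects, and hence on their left completions.
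\end{proof}

\begin{theorem}[Algebraization for $n$-stacks]\label{thm:alg}
  Let $(S,I)$ be an admissible pair, and let $p\colon X\to S$ be a finitely presented map from a special Artin stack. Then
  \begin{equation}\label{eq:alg}
    \Gamma(S,X)\too\lim_m\Gamma(S_m,X)
  \end{equation}
  is an equivalence.
\end{theorem}
\begin{proof}
  By Noetherian induction, we assume the theorem over every proper closed substack of $S$, for all $X$. It suffices to show that \eqref{eq:alg} is surjective on components for all $X$, since full faithfulness then follows by induction on $n$ using morphism spaces.

  \medskip\noindent{\bf Step 1: Reduce to the case where $S$ is reduced.}

  Suppose that $M\subset\OO_S$ is a non-zero ideal of square zero, and let $S'=V(M)$. The theorem holds over $S'$, so it suffices to compare the fibers of the two sides of \eqref{eq:alg} over a section $\sigma'\in\Gamma(S',X)$. The ideal of $S'\cap S_m$ in $S_m$ is $M_m=M/(M\cap I^{m+1})$. By (C), the fibers are the spaces of null-homotopies of an element, and of its image, under
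  \begin{equation*}
    \Map(\sigma'^*L_{X/S},M[1])\too\lim_m\Map(\sigma'^*L_{X/S},M_m[1]) .
  \end{equation*}
  This map is an equivalence, by the Artin--Rees lemma and Lemma \ref{lemma:derived}.

  From now on $S$ is reduced and non-empty, $\eta$ is a generic point of $S$, and $\xi=(\xi_m)$ is a formal section of $X$. If $X'\to X$ is finitely presented, $X'$ is special, and $\xi$ lifts to a formal section $\xi'$ of $X'$, then it suffices to algebraize $\xi'$. We will replace $(X,\xi)$ in this way finitely many times.

  \medskip\noindent{\bf Step 2: Locate the generic value of $\xi$.}

  The closure of $\eta$ meets $S_0$. Take a point of a smooth atlas of $S$ over this intersection, and let $R$ be the completion of its strict henselization. The map $\Spec R\to S$ is flat, so there is a geometric point $\bar t\colon\Spec L\to\Spec R$ over $\eta$. We fix $R$ and $\bar t$ for the rest of the proof. By Lemma \ref{lemma:local}, $\xi$ determines an $S$-map $\xi_R\colon\Spec R\to X$. We call
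  \begin{equation*}
    \bar x=\xi_R\circ\bar t
  \end{equation*}
  the \emph{center} of $\xi$, and write $x$ for the underlying point. The center of a lift of $\xi$ lies over the center of $\xi$.

  By Lemma \ref{lemma:derived}, the functors $\xi_m^*$ define a right t-exact tensor functor
  \begin{equation*}
    \Phi\colon\Dm(X)\too\Dm(S)
  \end{equation*}
  with $\Phi p^*\simeq1$. The complexes $\Phi(C)_R$ and $\xi_R^*C$ have the same reductions modulo the powers of $I$, so they are naturally isomorphic. Hence
  \begin{equation}\label{eq:center}
    \bar t^*\Phi\simeq\bar x^* .
  \end{equation}
  Similarly, for an ideal $J\subset\OO_X$, there is a unique ideal $\xi^{-1}(J)\subset\OO_S$ inducing the ideals $\xi_m^{-1}(J)$, and it induces $\xi_R^{-1}(J)$ on $R$. Hence
  \begin{equation}\label{eq:ideal}
    \eta\in V(\xi^{-1}(J))\iff x\in V(J) .
  \end{equation}

  Let $J$ be the ideal of the reduced closure of $x$. Since $S$ is reduced, $\xi^{-1}(J)$ vanishes near $\eta$, so its annihilator $K$ is the unit ideal near $\eta$. The formal section $\xi$ factors through the closed substack $V(JK)\subset X$, which agrees with $V(J)$ near $x$. Replacing $X$ by $V(JK)$, we arrange that $x$ is a reduced generic point. This does not change the groups $\pi_j(X,\bar x)$. We repeat this normalization after each replacement below.

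  \medskip\noindent{\bf Step 3: Lift $\xi$ to an $n$-bundle.}

  Let $P_x\in\Db(\G_x)$. We claim that there are an extension $P\in\Dm(X)$ of $P_x$, a vector bundle $E$ on $S$, and a lift of $\xi$ to $\V(P,p^*E)$, whose center $(\bar x,\varphi_{\bar t})$ has $\varphi_{\bar t}$ injective on $H^0(P_{\bar x})$.

  Choose an extension $P'$ of $P_x$ by Lemma \ref{lemma:extend}, and let $Q=\Phi(P')$. The point $\bar t$ induces an affine and faithfully flat map $g\colon\Spec L\to\G_\eta$. Complexes of vector spaces split, so there is a map $Q_{\bar t}\to H^0(Q_{\bar t})$ which is the identity on $H^0$. Its adjoint
  \begin{equation*}
    j_\eta^*Q\too g_*H^0(Q_{\bar t})
  \end{equation*}
  is injective on $H^0$. By (B), it factors through a coherent subsheaf $F$.

  The bundle $F$ embeds in $j_\eta^*E$ for some vector bundle $E$ on $S$. If $S$ is an algebraic space, we may take $E$ to be trivial. Otherwise, we extend $F^\vee$ to a coherent sheaf on $S$, write the extension as a quotient of a vector bundle $E^\vee$, and dualize over $\G_\eta$. We obtain a map $j_\eta^*Q\to j_\eta^*E$ which is injective on $H^0$.

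  Deligne's formula, which may be checked on an atlas, states that
  \begin{equation*}
    Rj_{\eta*}j_\eta^*E\simeq\colim_KR\mathcal{H}om(K,E) ,
  \end{equation*}
  where $K$ runs over the ideals which equal $\OO_S$ near $\eta$. By (B), our map extends to a map $\varphi\colon Q\otimes K\to E$ for some such $K$. Put $P=P'\otimes p^*K$. Then $P$ extends $P_x$, and $\Phi(P)\simeq Q\otimes K$. The restrictions of $\varphi$ to the $S_m$ define a lift of $\xi$ to $\V(P,p^*E)$. Its value over $R$ is $(\xi_R,\varphi_R)$, so its center is $(\bar x,\varphi_{\bar t})$. The claim follows from \eqref{eq:center}.

  \medskip\noindent{\bf Step 4: Kill the stabilizers of the center.}

  Write $\pi_j=\pi_j(X,\bar x)$. Suppose that $\pi_i\ne0$ for some $i\ge2$, and take $i$ minimal. Choose $c\in H^i(\G_x,N)$ with $c_*\ne0$, by Lemma \ref{lemma:cocycle}. Apply Step 3 to the cone of $c$, and replace $X$ by $\V(P,p^*E)$. The homotopy groups at the new center may be computed over $\G_x$. By Lemma \ref{lemma:bundle}, the groups $\pi_j$ with $j>i$ are unchanged, and $\pi_i$ is replaced by a proper closed subgroup.

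  The groups below $\pi_i$ may grow, but the process terminates. Indeed, the indices $i$ which occur are bounded. If the process were infinite, the largest index occurring infinitely often would yield an infinite strictly decreasing chain of closed subschemes of a Noetherian scheme. We may therefore assume that $\pi_j=0$ for all $j\ge2$.

  Now apply Step 3 to a vector bundle $P_x=N$ on which $\pi_1$ acts faithfully. Over $\G_x$, the new stack is the total space of $\mathcal{H}om(N,p^*E)$, so the higher homotopy groups remain trivial. An automorphism $\gamma$ of the new center which is trivial in $\pi_1(S,\bar t)$ satisfies $\varphi_{\bar t}\gamma=\varphi_{\bar t}$ on $N_{\bar x}$. As $\varphi_{\bar t}$ is injective, $\gamma=1$. This argument applies to points of $\pi_1$ over any $L$-algebra.

  We have arranged that $\G_x$ is an algebraic stack, and that the map of affine gerbes $p\colon\G_x\to\G_\eta$ is injective on stabilizers.

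  \medskip\noindent{\bf Step 5: Show that $p$ is an open immersion near $x$.}

  Consider the tensor functor
  \begin{equation*}
    \omega=j_\eta^*H^0\Phi\colon\Coh(X)\too\Coh(\G_\eta) .
  \end{equation*}
  By \eqref{eq:center}, its composite with the faithful exact functor $g^*$ is the fiber functor at the flat point $\bar x$. Thus $\omega$ is exact, and it kills the sheaves which vanish at $x$. It induces an exact tensor functor $\Coh(\G_x)\to\Coh(\G_\eta)$ which is left inverse to $p^*$. On endomorphisms of the unit, this gives a retraction of $k(\eta)\to k(x)$, so these fields are equal.

  By Tannaka duality for affine gerbes over a field \cite{Del}, every exact $k(\eta)$-linear tensor functor between these categories comes from a map of gerbes. Hence $p\colon\G_x\to\G_\eta$ has a section. Since it is injective on stabilizers, it is an isomorphism.

  Choose neighborhoods $X^\circ$ of $x$ and $U$ of $\eta$ as in Proposition \ref{prop:gerbe}, with $p(X^\circ)\subset U$. The map $\tau_0X^\circ\to\tau_0U$ is birational and of finite type, so we may assume that it is an isomorphism. The finitely presented map $X^\circ\to U$ is then an isomorphism over the generic point of $\tau_0U$. By the usual limit argument, applied first to its iterated diagonals, it is an isomorphism after we shrink $U$.

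  \medskip\noindent{\bf Step 6: Descend.}

  Let $J$ be an ideal defining $X\setminus X^\circ$. By \eqref{eq:ideal}, $V(\xi^{-1}(J))$ does not contain $\eta$. Shrink $U$ so that it misses this closed substack, let $K$ define $S\setminus U$, and replace $J$ by $JK$. We are now in the setting of Theorem \ref{thm:desc}, and $\xi^{-1}(J)\supset K^h$ for some $h$.

  The $Z_l=V(K^{l+1})$ are proper closed substacks of $S$. By the inductive hypothesis, $\xi$ determines a point
  \begin{equation*}
    \zeta\in\lim_l\Gamma(Z_l,X)\simeq\lim_l\lim_m\Gamma(Z_l\cap S_m,X) .
  \end{equation*}
  The ideals $\zeta_l^{-1}(J)$ and $\xi^{-1}(J)\OO_{Z_l}$ agree modulo every power of $I$, so they are equal. By Theorem \ref{thm:desc}, $\zeta$ comes from a section $\sigma\in\Gamma^\circ(S,X)$.

  Finally, Theorem \ref{thm:desc}, applied over each $S_m$, shows that
  \begin{equation*}
    \lim_m\Gamma^\circ(S_m,X)\too\lim_m\lim_l\Gamma(Z_l\cap S_m,X)
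  \end{equation*}
  is fully faithful. Both $\xi$ and the completion of $\sigma$ lie in the source, and both map to $\zeta$. Hence $\sigma$ algebraizes $\xi$.
\end{proof}

\section{Slices}\label{sec:slice}
Let $k$ be an algebraically closed field, let $X$ be a finitely presented Artin stack over $k$, and let $G$ be a linearly reductive group scheme over $k$. Given a map $\rho\colon BG\to X$ with underlying point $x$, the spaces
\begin{equation*}
  T^i=\Ext^i(x^*L_{X/k},k)
\end{equation*}
are finite dimensional representations of $G$. For a representation $M$, linear reductivity gives $\Ext^i_{BG}(\rho^*L_{X/k},M)=(T^i\otimes M)^G$.

\begin{theorem}[Slices for $n$-stacks]\label{thm:slice}
  Suppose that $X$ is special. For every map $\rho\colon BG\to X$, there are an affine $G$-scheme $W$ of finite type over $k$, a fixed point $w\in W(k)$, and a smooth map
  \begin{equation*}
    f\colon[W/G]\too X
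  \end{equation*}
  whose restriction to $[w/G]$ is isomorphic to $\rho$, and which induces an isomorphism $T_wW\cong T^0$.
\end{theorem}

We use the following result of Conrad and de Jong \cite[Theorem 3.2]{CdJ}. Let $F_2\to F_1\to F_0$ be an exact sequence of finite modules over a Noetherian local ring $(B,\fn)$. There is an $N$ such that any complex on the same modules which is congruent to it modulo $\fn^N$ has a cokernel with the same associated graded module.

\begin{proof}
  {\bf Step 1: Construct an equivariant hull.}

  Let $B=\Sym(T^0)^\vee$, with augmentation ideal $\fn$. We construct $G$-stable ideals $J_m\subset B$ and compatible maps
  \begin{equation*}
    \xi_m\colon[\Spec(B/J_m)/G]\too X .
  \end{equation*}
  Let $J_0=\fn$ and $\xi_0=\rho$. Let $J_1=\fn^2$, and let $\xi_1$ be the extension given by the identity in $(T^0\otimes(T^0)^\vee)^G$. For $m\ge1$, the obstruction to extending $\xi_m$ over $B/\fn J_m$ is an equivariant map
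  \begin{equation*}
    (T^1)^\vee\too J_m/\fn J_m .
  \end{equation*}
  Let $J_{m+1}/\fn J_m$ be its image, and choose an extension $\xi_{m+1}$.

  The same map is the obstruction to extending without equivariance. So $J_{m+1}$ is the least ideal between $\fn J_m$ and $J_m$ over which $\Spec(B/J_m)\to X$ extends. By induction, minimality gives $J_{m+1}+\fn^{m+1}=J_m$.

  For a local Artinian $k$-algebra $A$, let $D(A)$ be the set of components of the fiber of $X(A)\to X(k)$ at $x$. Since $X$ is infinitesimally cohesive, $D$ satisfies Schlessinger's conditions $(H_1)$--$(H_3)$. The construction above is his construction of a hull \cite[proof of Theorem 2.11]{Sch}. Thus $O=\lim_mB/J_m$ is a hull of $D$.

  It follows that $O$ is \emph{versal}: given a small extension $A'\to A$ and a local map $O\to A$, every extension of the induced $A$-point of $X$ to $A'$ is isomorphic, as an extension, to one induced by a lift $O\to A'$. Indeed, some lift exists because $O$ is a hull. The lifts, and the isomorphism classes of extensions, are compatible torsors under $T^0$.

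  \medskip\noindent{\bf Step 2: Algebraize.}

  Let $R$ be the completion of $B^G$ at the origin, and write $B_C=B\otimes_{B^G}C$ for a $B^G$-algebra $C$. By Example \ref{ex:complete}(3), there is an equivariant quotient $A$ of $B_R$ with $A/\fn^{m+1}A=B/J_m$ for all $m$. Theorem \ref{thm:alg}, applied to $S=[\Spec A/G]$ and $X\times S\to S$, algebraizes $(\xi_m)$ to a map
  \begin{equation*}
    \xi\colon[\Spec A/G]\too X .
  \end{equation*}

  \medskip\noindent{\bf Step 3: Approximate.}

  Choose finite dimensional representations $V_1$ and $V_2$, and an exact sequence of equivariant modules
  \begin{equation*}
    B_R\otimes V_2\xrightarrow{d_2}B_R\otimes V_1\xrightarrow{d_1}B_R\too A\too0 .
  \end{equation*}
  Assign to a $B^G$-algebra $C$ the set of triples $(d_2',d_1',f)$, where $(d_2',d_1')$ is an equivariant complex of this shape over $B_C$, and $f$ is an isomorphism class of maps $[\Spec(\coker d_1')/G]\to X$. This functor commutes with filtered colimits. By Artin approximation \cite[Theorem 1.12]{Art}, for each $N$ there is a triple over an affine \'etale neighborhood of the origin in $\Spec B^G$ which agrees with $(d_2,d_1,\xi)$ modulo $\fn^N$. Let $W=\Spec(\coker d_1')$, let $w$ be its origin, and let $O'=\hat\OO_{W,w}$.

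  Take $N\ge2$ so large that the result of Conrad and de Jong applies over the $\fn$-adic completion of $B$. Then $O$ and $O'$ have the same Hilbert function. By versality, the map $O\to O/\fn^N=O'/\fn^N$ lifts to a map $O\to O'$ compatible with the formal maps to $X$. This map is surjective because $N\ge2$, and so it is an isomorphism. Thus $O'$ is versal, and $T_wW\cong T^0$.

  Let $U\to X$ be a smooth atlas, and let $v$ be a $k$-point over $w$ of a smooth atlas $V\to W\times_XU$. Versality shows that the map of schemes $V\to U$ satisfies the infinitesimal lifting criterion at $v$. Hence $W\to X$ is smooth at $w$. Since $W\to[W/G]$ is faithfully flat, $f$ is smooth near $[w/G]$. By linear reductivity, some invariant function on $W$ vanishes on the non-smooth locus of $f$ and not at $w$. Inverting this function completes the proof.
\end{proof}

\begin{corollary}
  Suppose that $k$ has characteristic zero and that $X$ is special. For every $x\in X(k)$ and every reductive subgroup $G\subset\pi_1(X,x)$, there is a smooth map $([W/G],w)\to(X,x)$, with $W$ affine and $w$ fixed, which induces the inclusion of $G$.
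\end{corollary}
\begin{proof}
  The subgroup defines a map $BG\to\tau_1\G_x$. For $j\ge2$, the group $\pi_j(X,x)$ is a vector group on which $G$ acts linearly. The obstruction to lifting from $\tau_{j-1}\G_x$ to $\tau_j\G_x$ lies in $H^{j+1}(BG,\pi_j(X,x))=0$. We obtain a map $BG\to\G_x\to X$, to which the theorem applies.
\end{proof}

\section{Mapping Stacks}\label{sec:map}
Let $B$ be a ring of finite type over a field or over $\Z$. We recall Lurie's form of Artin's criterion \cite[Theorem 7.1.6]{Lur04} (see also \cite{Pri12}). A functor $F$ from simplicial $B$-algebras to spaces is a derived Artin $n$-stack, locally almost of finite presentation, if
\begin{enumerate}
\item it is an \'etale sheaf, and it is nilcomplete and infinitesimally cohesive;
\item its values on discrete rings are $n$-truncated, and for each $r$ it commutes with filtered colimits of $r$-truncated algebras;
\item it has a cotangent complex; and
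\item $F(R)\simeq\lim_mF(R/\fm^m)$ for every complete Noetherian local $B$-algebra $(R,\fm)$.
\end{enumerate}

\begin{theorem}\label{thm:map}
  Let $q\colon Z\to\Spec B$ be a proper flat algebraic space. Alternatively, let $B$ be a field and let $Z=[\Spec C/G]$, where $G$ is linearly reductive, $C$ is finitely generated, and $C^G=B$. Let $X\to Z$ be a finitely presented map from a special Artin stack. Then the Weil restriction
  \begin{equation*}
    A\longmapsto\Gamma(Z_A,X)
  \end{equation*}
  is an Artin stack, locally of finite presentation over $B$.
\end{theorem}
\begin{proof}
  View $X$ as a derived stack, and define $F$ on simplicial algebras by the same formula. Choose a smooth hypercover $U_\bullet\to Z$ by affine schemes. These are flat over $B$, and $F(A)$ is the totalization of the spaces $\Gamma((U_\bullet)_A,X)$. Conditions (1) and (2) therefore follow from the same properties of $X$; for (2), we use that totalizations of uniformly truncated spaces commute with filtered colimits.

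  The quasi-coherent derived category of $Z$ is generated by perfect complexes $P$, and each $Rq_*(P^\vee)$ is perfect. The functor $M\mapsto\Map(P_A,q^*M)$ on $A$-modules is thus corepresented by $(Rq_*P^\vee)^\vee\otimes_BA$. Passing to colimits, we see that $q^*$ has a left adjoint $q_+$ over every $A$, compatible with base change. Since $q$ is flat, $q_+$ preserves bounded above complexes. Hence $q_+\sigma^*L_{X/Z}$ is a cotangent complex for $F$ at $\sigma\in F(A)$.

  Condition (4) is Theorem \ref{thm:alg} for the pairs of Example \ref{ex:complete}(1) and (2). So $F$ is a derived Artin stack, and its restriction to discrete rings is an Artin stack.
\end{proof}

\begin{corollary}
  Let $X$ be a special Artin stack, finitely presented over a field. The following are Artin stacks, locally of finite presentation:
  \begin{enumerate}
  \item the stack $\Map(Z,X)$, for a proper algebraic space $Z$;
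  \item the stacks $\Map(B\Gm,X)$ and $\Map([\mathbb{A}^1/\Gm],X)$ of graded and filtered points; and
  \item the homotopy fixed points of an action of a linearly reductive group $G$ on $X$.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Apply the theorem to a projection $Z\times X\to Z$, or to $[X/G]\to BG$.
\end{proof}

\section{A Family of 2-Groups without a Slice}\label{sec:cusp}
In this section, we work over $\mathbb{C}$ and write $G=\Gm$. A class in $H^3(Y\times BG,\Gm)$ determines a family of central extensions of $G$ by $B\Gm$ over $Y$. As in \cite[Section 7]{Wol}, its classifying stack is obtained by pulling back the universal $K(\Gm,2)$-bundle. We construct a family which is trivial at a point of $Y$, but on no \'etale neighborhood of that point.

The class comes from a surface singularity. The mechanism is that of Mumford's non-torsion class in $H^2(-,\Gm)$, described in \cite{Gro}. The loop in the resolution graph plays the same role as in Weibel's computation of $K_{-2}$ \cite{Wei}.

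\begin{lemma}\label{lemma:torsion}
  If $V$ is a connected regular Noetherian scheme, then $H^m(V\times BG,\Gm)$ is torsion for $m\ge2$.
\end{lemma}
\begin{proof}
  Use the spectral sequence with $E_1^{a,b}=H^b(V\times G^a,\Gm)$. The rows $b\ge2$ are torsion, since the schemes are regular \cite[Proposition 1.4]{Gro}. The row $b=1$ is the constant cosimplicial group $\Pic(V)$, whose cohomology lies in degree $0$. The row $b=0$ is $\OO(V)^\times\oplus\Hom(G^a,\Gm)$, whose cohomology lies in degrees $0$ and $1$.
\end{proof}

Let $Y$ be the henselization at the origin $o$ of the surface
\begin{equation*}
  xyz+x^4+y^4+z^4=0 ,
\end{equation*}
and let $\pi\colon\widetilde Y\to Y$ be the blow-up of $o$. In the chart $y=xu$, $z=xv$, the blow-up has equation $uv+x(1+u^4+v^4)=0$, which is smooth along $x=0$. By symmetry, $\widetilde Y$ is regular. So $Y$ is an isolated hypersurface singularity, and it is normal. The exceptional fiber $E$ is the triangle $xyz=0$ in $\mathbb{P}^2$, and its ideal $\mathcal{I}$ restricts to $\OO_E(1)$. Its Picard scheme is $\Pic_E\cong\Gm\times\Z^3$.

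\begin{lemma}\label{lemma:pic}
  For a smooth variety $T$, restriction to $E$ identifies the \'etale sheaf $R^1(\pi\times T)_*\Gm$ with the pushforward from $o\times T$ of the sheaf represented by $\Pic_E$.
\end{lemma}
\begin{proof}
  Both sheaves vanish away from $o\times T$. Let $R'$ be the strict henselization of $Y\times T$ at a point of $o\times T$, and let $O$ be the corresponding strict henselization of $T$. We show that $\Pic(\widetilde Y_{R'})\to\Pic(E_O)$ is bijective.

  Suppose that $\mathcal{L}$ is trivial on $E_O$. Since $H^1(E,\OO(m))=0$ for $m\ge1$, the theorem on formal functions gives $H^1(\widetilde Y_{R'},\mathcal{I}\mathcal{L})=0$. A trivialization on $E_O$ therefore lifts to a section of $\mathcal{L}$. It vanishes nowhere, since every closed point lies on $E_O$.

  The group $\Pic(E_O)=O^\times\times\Z^3$ is generated by the $O$-points of the smooth locus of $E$. Lift a local equation of such a point $a$ to a function on an open subset of $\widetilde Y_{R'}$. Its zero scheme is quasi-finite over $R'$ at the closed point of $a$. Since $R'$ is henselian, the zero scheme has an open and closed part which contains that point and is local and finite over $R'$. This part is a Cartier divisor on $\widetilde Y_{R'}$ which restricts to $a$.
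\end{proof}

\begin{proposition}\label{prop:class}
  There is a non-zero class $\alpha\in H^3(Y\times BG,\Gm)$ whose restriction to $o\times BG$ is zero.
\end{proposition}
\begin{proof}
  Consider the Leray spectral sequence for the map of simplicial schemes $\widetilde Y\times G^\bullet\to Y\times G^\bullet$. By normality, $\pi_*\Gm=\Gm$. By Lemma \ref{lemma:pic},
  \begin{equation*}
    E_2^{1,1}=H^1(BG,\Pic_E)=\Hom(G,\Pic_E)=\Z .
  \end{equation*}
  The kernel of $d_2\colon E_2^{1,1}\to H^3(Y\times BG,\Gm)$ is a subquotient of $H^2(\widetilde Y\times BG,\Gm)$, which is torsion by Lemma \ref{lemma:torsion}. So $d_2$ is injective. The group $H^3(BG,\Gm)$ is also torsion, and we may take $\alpha$ to be a non-zero multiple of $d_2(1)$.
\end{proof}

\begin{theorem}\label{thm:cusp}
  There is a finitely presented Artin 2-stack $X$ over $\mathbb{C}$, with $\pi_1\cong\pi_2\cong\Gm$ at every geometric point, and a map $\rho\colon BG\to X$ inducing an isomorphism on $\pi_1$, with the following property. There is no affine $G$-scheme $W$ with a fixed point $w$ and a smooth map $[W/G]\to X$ which restricts to $\rho$ on $[w/G]$.
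\end{theorem}
\begin{proof}
  The class $\alpha$ is defined over an affine \'etale neighborhood $Y_1$ of the origin in the surface. Let $X\to Y_1\times BG$ be the pullback of the universal $K(\Gm,2)$-bundle along
  \begin{equation*}
    \alpha\colon Y_1\times BG\too K(\Gm,3) .
  \end{equation*}
  This map is smooth and finitely presented, and $X$ has the stated homotopy groups. A trivialization of $\alpha$ on $o\times BG$ gives $\rho$.

  Suppose that $[W/G]\to X$ exists. Then $W\to Y_1$ is smooth and $G$-invariant, so the fixed locus $W^G\to Y_1$ is smooth \cite[Proposition A.8.10]{CGP}. Since $Y$ is henselian, there is a $Y_1$-map $Y\to W^G$ through $w$. Consider the composite
  \begin{equation*}
    Y\times BG\too[W/G]\too X\too Y_1\times BG .
  \end{equation*}
  Its second component is a line bundle of weight one on $Y\times BG$. As $Y$ is local, this is the tautological bundle, and the composite is isomorphic to the natural map. Since it factors through $X$, the class $\alpha$ vanishes on $Y\times BG$. This contradicts Proposition \ref{prop:class}.
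\end{proof}

\begin{remark}
  The example also shows that Theorems \ref{thm:alg} and \ref{thm:map} fail for stacks whose stabilizers are merely affine. For the first, note that the proof of Theorem \ref{thm:slice} uses the hypothesis on stabilizers only through Theorem \ref{thm:alg}. For the second, the Weil restriction of $X\to BG$ is formally smooth over $Y_1$, by (C) and linear reductivity. If it were an Artin stack locally of finite presentation, then $\rho$ would extend over $Y\times BG$.

  Our results do not decide the case of higher stabilizers which contain no torus but are not unipotent, such as finite groups in characteristic zero.
\end{remark}

\end{document}
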